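\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,mathtools}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\VV}{\mathsf{V}}
\newcommand{\Aa}{\mathsf{A}}
\newcommand{\Cost}{\mathfrak{C}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Tiso}{T_{\mathrm{iso}}}
\newcommand{\Obs}{\mathrm{Obs}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\ad}{ad}
\DeclarePairedDelimiter\norm{\|}{\|}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
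\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{An isoperimetric threshold for the observability cost\\ of the wave equation with potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the cost of observing waves with a time-independent potential on a compact Riemannian manifold when geometric control fails.
For every bounded potential, we prove that the cost is exponential in the frequency as long as the time is below an explicit isoperimetric time, the volume of an unobserved region divided by the flux through its boundary. For a large potential $\lambda V$ the same argument gives a cost exponential in $\sqrt\lambda$.
In the other direction, we introduce a scattering control condition under which almost every small perturbation of class $C^k$ makes the cost polynomial, although rays remain trapped.
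The two results meet when the unobserved region is a cylinder or a barrel: the minimal time for observability with a finite loss of derivatives is then exactly the mean chord length of the region.
The proofs combine a count of channels, a Carleman estimate and free probability.
\end{abstract}

\begin{quote}\small
\textbf{Keywords:} Wave equation, Observability cost, Large potential, Cheeger constant, Random potential, Semiclassical analysis.

\textbf{Mathematics Subject Classification:} 93B07, 93B05, 35L05, 35R60, 60B20.
\end{quote}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction, notations and results}
\subsection{Background and motivation}

Throughout, $(M,g)$ is a smooth closed connected Riemannian manifold of dimension $d\geq2$, and $\omega\subset M$ is open and nonempty. A \emph{potential} is a real function $\VV\in L^\infty(M)$ with positive essential infimum. We consider
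\begin{equation}\label{eq:WE}\tag{WE}
\partial_t^2u-\Delta_gu+\VV u=0\quad\text{in }\RR\times M .
\end{equation}
With $\Aa=(-\Delta_g+\VV)^{1/2}$, the conserved energy is $\mathscr E(u)=\frac12(\norm{\Aa u}^2_{L^2}+\norm{\partial_tu}_{L^2}^2)$.

\begin{definition}
For $T>0$ and $\Lambda\in(0,\infty]$, the \emph{observability cost} $\Cost(\VV,T,\Lambda)\in[0,\infty]$ is the best constant in
\[
\mathscr E(u)\leq\Cost(\VV,T,\Lambda)\int_0^T\norm{\partial_tu(t)}^2_{L^2(\omega)}\dd t,
\]
among solutions of~\eqref{eq:WE} whose data lie in the range of $\one_{[0,\Lambda]}(\Aa)$. We write $\Cost(\VV,T)$ when $\Lambda=\infty$.
\end{definition}

\paragraph{Dependence on the frequency.}
If every geodesic of length $T$ meets $\omega$ (the geometric control condition, GCC), then $\Cost(\VV,T)$ is finite~\cite{RT74,BLR92}. Without GCC, one still has $\Cost(\VV,T,\Lambda)\leq Ce^{C\Lambda}$ for $T>2\sup_x\dist_g(x,\omega)$, by Laurent--L\'eautaud~\cite{LL19}; see also~\cite{BKL16}. For \emph{analytic} coefficients, Lebeau~\cite{Leb92} showed that this rate is attained once a geodesic stays away from $\overline\omega$. Allibert~\cite{All98} studied it on surfaces of revolution, and Koch--R\"uland--Salo~\cite{KRS21} derived instability results from entropy estimates. For merely smooth coefficients, Gaussian beams only show that the cost is superpolynomial.

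\paragraph{Dependence on the potential.}
Upper bounds exponential in a power of $\norm{\VV}_{L^\infty}$ are proved in~\cite{Zua93,DZZ08,LL16}. For $\VV=\lambda V$ with $V$ smooth and positive, Yax~\cite{Yax26} proved that the cost is bounded in $\lambda$ if and only if GCC holds together with its analogue for the flow of $(|\xi|_g^2+V)^{1/2}$. The same paper obtains the lower bound $e^{c\sqrt\lambda}$ when $V$ has a well outside $\overline\omega$.

These results leave open what decides, when some ray escapes observation, whether the cost is exponential. We show that outside the analytic category a \emph{volume} condition takes over from the condition on rays. It gives an obstruction that no bounded potential can remove. Above the corresponding time, in the geometries of Theorem~\ref{th:barrel}, the exponential cost disappears for almost every potential of finite smoothness.

\subsection{Main results}

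Fix $V\in C^\infty(M)$ with $V>0$. At frequency $1/h$, the potential $\lambda V$ enters through $\mu=\lambda h^2$. We set
\[
p_\mu(x,\xi)=|\xi|_g^2+\mu V(x),\qquad \Sigma_\mu=\{p_\mu=1\},
\]
and write $\varphi_t$ for the Hamiltonian flow of $p_\mu/2$ and $\pi:T^*M\to M$ for the projection. For $\mu>0$ the trajectories in $\Sigma_\mu$ are, after rescaling $\xi$, those of~\cite{Yax26}. The value $\mu=0$ gives the geodesic flow and describes a fixed potential at high frequency.

\subsubsection{Exponential cost and the isoperimetric time}

Let $\mathsf b_k$ be the volume of the unit ball of $\RR^k$. For a smooth open set $U$ with $\overline U\cap\overline\omega=\emptyset$, put
\[
\mathcal N_\mu(U)=d\,\mathsf b_d\int_{U\cap\{\mu V<1\}}(1-\mu V)^{\frac d2-1},
\qquad
\mathcal F_\mu(U)=\mathsf b_{d-1}\int_{\partial U}(1-\mu V)_+^{\frac{d-1}2}.
\]
These are the Liouville volume of $\Sigma_\mu$ over $U$ and the incoming flux through $\partial U$. The \emph{isoperimetric time} is
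\[
\Tiso(\mu)=\sup\{T\geq 0:\ T\mathcal F_\mu(U)<\mathcal N_\mu(U)\text{ for some such }U\}\in[0,\infty],
\]
with $\sup\emptyset=0$. In particular $\Tiso(0)=d\,\mathsf b_d/(\mathsf b_{d-1}\mathfrak h)$, where $\mathfrak h=\inf|\partial U|/|U|$ is the Cheeger constant of $M\setminus\overline\omega$.

\begin{theorem}\label{th:exp}
Let $\mu\geq0$ and $0<T<\Tiso(\mu)$. There are $c,h_0>0$ such that, for $h<h_0$ and every potential $\VV\geq h$ with $\norm{\VV-\mu h^{-2}V}_{L^\infty}\leq h^{-1}$,
\[
\Cost(\VV,T,2/h)\geq e^{c/h}.
\]
\end{theorem}

Taking $\mu=0$, or $h=\sqrt{\mu/\lambda}$, we obtain the following.

\begin{corollary}\label{cor:exp}
\begin{enumerate}
\item If $T<\Tiso(0)$, every potential satisfies $\Cost(\VV,T,\Lambda)\geq e^{c\Lambda}$ for large $\Lambda$.
\item If $T<\sup_{\mu>0}\Tiso(\mu)$, then $\Cost(\lambda V+q,T)\geq e^{c\sqrt\lambda}$ for every real $q\in L^\infty(M)$ and all large $\lambda$.
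\end{enumerate}
\end{corollary}

Thus the upper bound of~\cite{LL19} is optimal on \emph{every} smooth manifold, for every $T$, provided $\omega$ is a small enough ball. A well outside $\overline\omega$ is the case $\mathcal F_\mu(U)=0<\mathcal N_\mu(U)$. There $\Tiso(\mu)=\infty$, and we recover the rate $e^{c\sqrt\lambda}$ of~\cite{Yax26}.

\subsubsection{The exact threshold}

Let $(e_j)$ be a real orthonormal basis with $-\Delta_ge_j=\nu_j^2e_j$, and let $(g_j)$ be independent standard Gaussian variables. We fix $s>d/2$ and define
\begin{equation}\label{eq:q}
q=\sum_jg_j(1+\nu_j^2)^{-s/2}e_j .
\end{equation}
Almost surely, $q\in C^\alpha(M)$ for all $\alpha<s-d/2$. Since $s$ is arbitrary, $\varepsilon q$ can be as small as we like in any given $C^k$ norm. We use the non-looping condition of~\cite{SZ02}:
\begin{equation}\label{NL}\tag{NL$_\mu$}
\begin{gathered}
\text{for each $x$ with $\mu V(x)<1$, almost no $\xi\in\Sigma_\mu\cap T_x^*M$}\\
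\text{satisfies $\pi\varphi_t(x,\xi)=x$ for some $t\neq0$.}
\end{gathered}
\end{equation}

A \emph{barrel} is a set $\Bc=[0,L]\times N$ lying in an open subset of $M$ isometric to $(I\times N,\ \mathrm dx^2+R(x)^2g_N)$. Here $I\supset[0,L]$ is an open interval, $N$ is a closed manifold, and $R\geq R(0)=R(L)$ on $[0,L]$. Its \emph{mean chord length} is
\[
T_\Bc=\frac{d\,\mathsf b_d\,|\Bc|}{\mathsf b_{d-1}\,|\partial\Bc|}.
\]
A barrel contains complete geodesics, so $\omega=M\setminus\Bc$ satisfies GCC in no time.

\begin{theorem}\label{th:barrel}
Let $\Bc$ be a barrel, let $\omega=M\setminus\Bc$, and assume \textup{(NL$_0$)}.
\begin{enumerate}
\item If $T<T_\Bc$, then for \emph{every} potential, $\Cost(\VV,T,\Lambda)\geq e^{c\Lambda}$ for large $\Lambda$.
\item For almost every $q$, every $T>T_\Bc$, and every potential $\VV=V_0+\varepsilon q$ with $V_0\in C^\infty(M)$ and $\varepsilon>0$, one has $\Cost(\VV,T,\Lambda)\leq C\Lambda^{2s+4}$ for all $\Lambda\geq1$.
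\item If $T>T_\Bc$, then $\liminf_{\Lambda\to\infty}\Lambda^{-1}\log\Cost(\VV,T,\Lambda)=0$ for a residual set of positive $\VV\in C^\infty(M)$.
\end{enumerate}
\end{theorem}

The third point shows that Lebeau's lower bound does not extend from analytic to smooth potentials.

\subsubsection{Polynomial cost and the scattering control condition}

Let $\Tc_{\mu,T}$ be the compact set of points of $\Sigma_\mu$ whose trajectory avoids $\omega$ during $(0,T)$. For a function $f$ on $T^*M$ vanishing near $(x,\xi)$, set
\[
\mathcal Sf(x,\xi)=\int_{|\eta|_g=|\xi|_g}\frac{f(x,\eta)}{|\xi-\eta|_g^{2s}}\,\frac{\mathrm dS(\eta)}{|\xi|_g},
\]
with $\mathcal Sf(x,0)=0$. This is the gain term of the linear Boltzmann operator attached to the field~\eqref{eq:q}; compare~\cite{Spo77}.

\begin{definition}\label{df:SCC}
The \emph{scattering control condition} $\mathrm{SCC}(\mu,T)$ holds if there are $a\in C_c^\infty(T^*M;\RR)$ and $\theta\in C_c^\infty((0,T)\times T^*M;\RR^m)$, for some $m$, with the following properties. We write $a_t=a\circ\varphi_{-t}$ and $b_t=\theta_t\circ\varphi_{-t}$.
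\begin{enumerate}
\item $\supp a\cap\supp\theta_t=\emptyset$ for all $t$, uniformly in $t$, and $\pi\varphi_t(\rho)\in\omega$ for all $(t,\rho)\in\supp\partial_t\theta$.
\item $G(\rho):=\int_0^T\big(a_t^2\,\mathcal S|b_t|^2\big)(\varphi_t\rho)\dd t>1$ for all $\rho\in\Tc_{\mu,T}$.
\item The $m\times m$ matrix $H(\rho):=\int_0^T\big(b_tb_t^{\mathsf T}\,\mathcal Sa_t^2\big)(\varphi_t\rho)\dd t$ has norm $<1$ for all $\rho\in\Sigma_\mu$.
\end{enumerate}
\end{definition}

We call \emph{chord} a piece of trajectory with both endpoints in $\omega$. The function $a$ weighs the unobserved rays and $\theta$ weighs the chords. The condition asks that there be more chords than unobserved rays to be scattered into them. If $\Tc_{\mu,T}=\emptyset$, it holds with $a=0$ and $\theta=0$. For large times it follows from the \emph{crossing condition}
\begin{equation}\label{CC}\tag{CC$_\mu$}
\begin{gathered}
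\text{every trajectory in $\Sigma_\mu$ that never meets $\omega$ passes through}\\
\text{a point of $M$ lying on a chord in $\Sigma_\mu$.}
\end{gathered}
\end{equation}

\begin{proposition}\label{pr:CC}
If~\eqref{CC} holds, then $\mathrm{SCC}(\mu,T)$ holds for some $T$.
\end{proposition}

\begin{theorem}\label{th:fixed}
Assume \textup{(NL$_0$)} and $\mathrm{SCC}(0,T_1)$. For almost every $q$, every $T>T_1$, and every potential $\VV=V_0+\varepsilon q$ with $V_0\in C^\infty(M)$ and $\varepsilon>0$, there is $C$ such that all solutions of~\eqref{eq:WE} satisfy
\begin{equation}\label{eq:loss}
\mathscr E(\Aa^{-s-2}u)\leq C\int_0^T\norm{\partial_tu(t)}_{L^2(\omega)}^2\dd t .
\end{equation}
\end{theorem}

By the usual duality, \eqref{eq:loss} means that all data in $D(\Aa^{s+3})\times D(\Aa^{s+2})$ can be driven exactly to rest in time $T$ by a control in $L^2((0,T)\times\omega)$.

For large potentials, let $\mathcal M$ be the compact set of $\mu\geq0$ for which some trajectory in $\Sigma_\mu$ never meets $\omega$. By~\cite{Yax26}, $\Cost(\lambda V,T)$ is bounded in $\lambda$ for some $T$ exactly when $\mathcal M=\emptyset$.

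\begin{theorem}\label{th:large}
Assume that $0\notin\mathcal M$, that~\eqref{CC} holds for $\mu\in\mathcal M$, and that~\eqref{NL} holds for $\mu$ near $\mathcal M$. There is $T$ such that, for almost every $q$ and every $\varepsilon>0$,
\[
\Cost(\lambda V+\varepsilon q,T)\leq C\lambda^{2s+2}\qquad\text{for all large }\lambda .
\]
\end{theorem}

The perturbation here does not depend on $\lambda$, and it does not affect the classical flow.

\subsubsection{Examples}

\begin{proposition}\label{pr:examples}
\begin{enumerate}
\item \textup{(NL$_0$)} holds on any product of a circle with a closed manifold. It also holds if $(M,g)$ is analytic with infinite fundamental group.
\item \textup{(CC$_0$)} holds for every $\omega$ on any surface and on any flat torus.
\item Let $(M,g)$ be an analytic surface with infinite fundamental group, and let $V$ be analytic. Let $\gamma$ be a simple closed trajectory in $\Sigma_{\mu_0}$, with $\mu_0\max V<1$, which is not a geodesic and contains no critical point of $V$. If $M\setminus\omega$ is a thin enough closed tube around $\gamma$, then $\mathcal M\neq\emptyset$ and Theorem~\ref{th:large} applies.
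\end{enumerate}
\end{proposition}

Consider a flat torus, product of circles, observed outside a slab of width $L$. Unique continuation holds for $T>L$, and GCC never holds. The threshold of Theorem~\ref{th:barrel} is $\pi L/2$ in dimension two and $2L$ in dimension three. The theorem also applies to the standard torus of revolution in $\RR^3$, observed from a symmetric band around its inner equator. In that case a stable closed geodesic is left unobserved.

\begin{remark}
We prove that $\Tiso(0)$ is the exact threshold only for barrels. It cannot be so in every geometry, since finite speed of propagation is an independent obstruction. In general we have a necessary condition (Theorem~\ref{th:exp}) and a sufficient one (Theorem~\ref{th:fixed}). For $C^\infty$ potentials, our upper bound holds only along a sequence of frequencies.
\end{remark}

\subsection{Sketch of proofs and plan of the paper}

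\begin{itemize}
\item For the upper bounds, an unobserved wave is scattered by $q$ into chords, and the scattered signal is the difference of the two measurements made at the ends of a chord. To first order this signal is given by a Gaussian matrix, the \emph{Born operator}. Section~\ref{section:Born} computes its two variances, which are the quantizations of $G$ and $H$. We then bound its smallest singular value with the theorem of Bandeira--Boedihardjo--van Handel~\cite{BBH23}. Section~\ref{section:CS} deduces Theorems~\ref{th:fixed} and~\ref{th:large}.
\item For the lower bound (Section~\ref{section:CN}), we compare the number of modes in $U$ with the number of samples needed to describe their propagating traces on $\partial U\times(0,T)$. This is a Nyquist count in the spirit of Landau~\cite{Lan67}. Below $\Tiso$, some combination of modes has no propagating trace. A Carleman estimate of Lebeau--Robbiano type~\cite{LR95} then makes it exponentially small near $\partial U$.
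\end{itemize}

Section~\ref{section:prelim} fixes the semiclassical tools, and Section~\ref{section:examples} proves Theorem~\ref{th:barrel} and the two propositions. Appendix~\ref{app} contains the random matrix lemma. Small random perturbations have been used for other spectral problems, for instance in~\cite{Sjo14,IV24}.

\section{Geometric and pseudodifferential calculus preliminaries}\label{section:prelim}

We set $P=-h^2\Delta_g+\mu V$ and $U(t)=e^{-itP/2h}$. In Sections~\ref{section:prelim}--\ref{section:CS} we also allow $V=0$. All estimates are locally uniform in $\mu$.

We use the semiclassical calculus of~\cite{Zwo12} and~\cite[Appendix E]{DZ19}: a quantization $\Op$, the class $\Psi^{\mathrm{comp}}$ of compactly microlocalized operators, Egorov's theorem, and the symbol classes $S_\delta$ with $\delta<1/2$. We write $e\prec e'$ if $e'=1$ near $\supp e$. Three standard facts will be needed.

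\paragraph{Short-time propagator.}
Let $B,B'\in\Psi^{\mathrm{comp}}$ be microsupported in $\{\xi\neq0\}$. There are $t_0,c>0$ such that, for $|\sigma|\leq t_0$, the kernel of $BU(\sigma)B'$ is $O(h^{-d})$ and
\begin{equation}\label{eq:kernel}
|(BU(\sigma)B')(x,y)|\leq C_kh^{-d}\langle\sigma/h\rangle^{-k}\qquad\text{if }\dist_g(x,y)\leq c|\sigma| .
\end{equation}
This is non-stationary phase in the WKB parametrix, since the velocity does not vanish. For bounded $\tau$, the operator $BU(h\tau)B'$ is pseudodifferential, with principal symbol $bb'e^{-i\tau p_\mu/2}$.

\paragraph{Products of kernels.}
Let $K_1\odot K_2$ be the operator whose kernel is the pointwise product of the two kernels. If $K_1,K_2$ are compactly microlocalized, with symbols $k_1,k_2\in S_\delta$, then $K_1\odot K_2$ is pseudodifferential, with principal symbol
\begin{equation}\label{eq:schur}
(2\pi h)^{-d}\int_{T_x^*M}k_1(x,\eta)\,k_2(x,\xi-\eta)\dd\eta .
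\end{equation}
In a chart, the corresponding formula for left symbols is exact.

\paragraph{Separated spectra.}
Let $\Pi_1$ be the spectral projector of a selfadjoint operator $P_1$ on a bounded interval. Let $\Pi_2$ be that of $P_2$ on a set at distance at least $D$ from this interval. Then~\cite{DK70}
\begin{equation}\label{eq:DK}
\norm{\Pi_2B\Pi_1}\leq D^{-1}\norm{\Pi_2(P_2B-BP_1)\Pi_1}.
\end{equation}

\begin{lemma}\label{lem:mult}
Let $B\in\Psi^{\mathrm{comp}}$ and $A\in\Psi^0$ have disjoint microsupports.
\begin{enumerate}
\item If $\phi\in C^\alpha(M)$, then $\norm{B^*\phi A}\leq Ch^\alpha\norm\phi_{C^\alpha}$.
\item If $A\in\Psi^{\mathrm{comp}}$, and $\psi\in C_c^\infty(0,\infty)$ equals $1$ on a large enough compact interval, then
\[
\norm{B^*\big(\phi-\psi(-h^2\Delta_g)\phi\big)A}=O(h^\infty)\norm\phi_{L^2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In a chart, multiplication by $e^{ix\cdot\zeta/h}$ translates momenta by $\zeta$. Hence $B^*e^{ix\cdot\zeta/h}A=O(h^\infty)$ for small $\zeta$. If $A\in\Psi^{\mathrm{comp}}$, this operator is also $O(h^\infty\langle\zeta\rangle^{-\infty})$ for large $\zeta$. Expanding $\phi$ in plane waves gives the second point. It also shows that $\chi(-h^2\Delta_g)\phi$ contributes $O(h^\infty)$ to the first one, if $\chi=1$ near $0$ has small support. The rest of $\phi$ is $O(h^\alpha)$ in $L^\infty$.
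\end{proof}

From now on we fix a non-integer $\alpha>0$ with
\begin{equation}\label{eq:alpha}
s-\tfrac d2-\tfrac12<\alpha<s-\tfrac d2 .
\end{equation}

\section{The Born operator of a random potential}\label{section:Born}

In this section we assume $\mathrm{SCC}(\mu_0,T)$, that $\Tc=\Tc_{\mu_0,T}$ is nonempty, and that~\eqref{NL} holds for $\mu$ near $\mu_0$.

\subsection{Definition and first reductions}

There is $c_0>0$ such that $|\xi-\eta|\geq c_0$ whenever $(x,\xi)\in\supp a_t$ and $(x,\eta)\in\supp b_t$. Consequently $G$ and $H$ are smooth in $\rho$ and continuous in $\mu$. We multiply $a$ and $\theta$ by a cutoff $\chi((p_{\mu_0}-1)/\delta)$ with $\delta$ small, and we restrict $\mu$ to a small neighborhood of $\mu_0$. We can then find $\epsilon>0$ and cutoffs $e_1\prec e_2$, with values in $[0,1]$ and equal to $1$ near $\Tc$, such that
\begin{equation}\label{eq:GH}
G\geq(1+3\epsilon)e_2^2,\qquad\norm H\leq1-\epsilon\qquad\text{on }T^*M,
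\end{equation}
and $a\neq0$ on $\supp e_2$. The first property in Definition~\ref{df:SCC} persists for these $\mu$. Since $\{p_\mu=E\}$ is a dilate of $\Sigma_{\mu/E}$, loops have measure zero on all the energy spheres that meet the supports.

For a function $\phi$ on $M$, the \emph{Born operator} is
\[
X(\phi)=\int_0^T\Op(\theta_t)^*U(-t)\,\phi\,U(t)\Op(a)\dd t\ :\ L^2(M)\to L^2(M)^m .
\]
By Egorov's theorem,
\begin{equation}\label{eq:form}
X(\phi)=\int U(-t)B_t^*\,\phi\,A_tU(t)\dd t,
\end{equation}
where $A_t,B_t\in\Psi^{\mathrm{comp}}$ depend smoothly on $t$ and have symbols $a_t,b_t$. We may take both families compactly supported in $t\in(0,T)$.

If $(x,\xi)\in\supp a_t$ and $(x,\eta)\in\supp b_t$, then $|\xi|^2-|\eta|^2=O(\delta)$ and $|\xi-\eta|\geq c_0$. Hence $|\xi|,|\eta|\geq c_0/3$. We may therefore cut both families off to $\{|\xi|\geq c_0/5\}$, since the parts removed are spatially disjoint from the other operator. This changes $X(\phi)$ by $O(h^\infty)\norm\phi_{L^2}$ in Hilbert--Schmidt norm, and it does not change $G$ or $H$.

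Take $\psi$ as in Lemma~\ref{lem:mult}, equal to $1$ near all the values $|\xi-\eta|^2$ that occur, and set
\[
q_h=\psi(-h^2\Delta_g)q,\qquad X=X(q_h),\qquad\sigma_h^2=(2\pi h)^{1-d}h^{2s}.
\]
The field $q_h$ involves $O(h^{-d})$ Gaussian variables. Its covariance $\mathcal C_h$ is $h^{2s}$ times an element of $\Psi^{\mathrm{comp}}$ with principal symbol $\psi(|\zeta|^2)^2|\zeta|^{-2s}$.

\subsection{The two variances}

\begin{proposition}\label{pr:var}
In operator norm, as $h\to0$,
\[
\EE X^*X=\sigma_h^2\big(\Op(G)+o(1)\big),\qquad\EE XX^*=\sigma_h^2\big(\Op(H)+o(1)\big).
\]
\end{proposition}

\begin{proof}
Let $Y$ be of the form~\eqref{eq:form} with $\phi=q_h$, where $B_t$ is scalar and $A_t$ is a row of operators. We claim that
\begin{equation}\label{eq:claim}
\EE Y^*Y=\sigma_h^2\Big(\Op\Big(\int\big(a_t^*a_t\,\mathcal S|b_t|^2\big)\circ\varphi_t\dd t\Big)+o(1)\Big).
\end{equation}
The first formula follows by applying this to each component of $X$, and the second by applying it to $X^*$. We have
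\[
\EE Y^*Y=\iint U(-t)A_t^*\big(K_{t,t'}\odot\mathcal C_h\big)A_{t'}U(t')\dd t\dd t',\qquad K_{t,t'}=B_tU(t-t')B_{t'}^* .
\]

\emph{Short times.} The kernel of $\mathcal C_h$ is $O(h^{2s-d}\langle\dist_g(x,y)/h\rangle^{-\infty})$. By~\eqref{eq:kernel} and Schur's test,
\[
\norm{K_{t,t'}\odot\mathcal C_h}\leq C_kh^{2s-d}\langle(t-t')/h\rangle^{-k},\qquad|t-t'|\leq t_0 .
\]
Put $t'=t-h\tau$. By dominated convergence, it is enough to compute the integrand for bounded $\tau$. We write $U(t')=U(-h\tau)U(t)$ and use~\eqref{eq:schur}. The operator standing between $U(-t)$ and $U(t)$ is then pseudodifferential, with principal symbol
\[
(2\pi h)^{-d}h^{2s}\,(a_t^*a_t)(x,\xi)\int|b_t(x,\eta)|^2\,e^{i\tau(|\xi|^2-|\eta|^2)/2}\,|\xi-\eta|^{-2s}\dd\eta .
\]
This symbol decays rapidly in $\tau$, together with its derivatives, because $\eta\neq0$ on $\supp b_t$. Integrating it against $h\dd\tau$ gives $\sigma_h^2\,a_t^*a_t\,\mathcal S|b_t|^2$. By Egorov's theorem, the region $|t-t'|\leq t_0$ contributes exactly the right-hand side of~\eqref{eq:claim}.

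\emph{Long times.} Let $\mathcal L$ be the closed set of $(x,\eta)$ such that $\pi\varphi_\sigma(x,\eta)=x$ for some $t_0\leq|\sigma|\leq T$. If the microsupports of the $B_t$ avoid $\mathcal L$, the kernel of $K_{t,t'}$ is $O(h^\infty)$ near the diagonal for $|t-t'|\geq t_0$. In that case~\eqref{eq:claim} is proved.

In general, $\mathcal L$ has measure zero in each relevant energy sphere. Given $\kappa>0$, Dini's theorem provides a cutoff $\chi$, equal to $1$ near $\mathcal L$, whose integral over each of these spheres is at most $\kappa$. This is uniform in $x$, in $\mu$ and in the energy. Split $B_t$ by means of $\chi$, which gives $Y=Y'+Y''$ with~\eqref{eq:claim} valid for $Y'$. Split $Y''$ further into a bounded number of pieces whose time supports have length at most $t_0$. The short-time computation applies to each piece. Since $Y\mapsto\norm{\EE Y^*Y}^{1/2}$ is a seminorm, we get
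\[
\norm{\EE Y''^*Y''}\leq(C\kappa+o(1))\sigma_h^2,
\]
with $C$ independent of $\kappa$. Letting $h\to0$ and then $\kappa\to0$ proves~\eqref{eq:claim}.
\end{proof}

\subsection{The covariance of the entries}

For a small $\gamma>0$, let $\Pi$ be the spectral projector of $P$ on $[1-h^{1-\gamma},1+h^{1-\gamma}]$.

\begin{proposition}\label{pr:HS}
If $\gamma$ is small enough, then $\norm{X(\phi)\Pi}_{\HS}^2\leq Ch^{1-d+\gamma}\norm\phi_{L^2}^2$ for all $\phi\in L^2(M)$.
\end{proposition}

\begin{proof}
We treat one component of $X$. Integrating by parts in $t$ in~\eqref{eq:form} gives $\norm{\ad_P^kX(\phi)}_\HS\leq C_kh^{k-d/2}\norm\phi_{L^2}$. Let $F=F_0((P-1)/h^{4\gamma})$, with $F_0$ a cutoff equal to $1$ on $[-1,1]$. In an eigenbasis of $P$ we see that $(1-F)X(\phi)\Pi$ is negligible in Hilbert--Schmidt norm. As $F$ and $\Pi$ commute with $U(t)$, it remains to bound $\norm{FB^*\phi A\Pi}_\HS$ for $A=A_t$ and $B=B_t$.

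Choose a Schwartz function $\Psi_0\geq\one_{[-1,1]}$ with compactly supported Fourier transform, and put $\Psi(E)=\Psi_0((E-1)/h^{1-\gamma})$. Then
\[
\norm{FB^*\phi A\Pi}_\HS^2\leq\tr(\overline\phi K_1\phi K_2)=\big\langle(K_1\odot\overline{K_2})\phi,\phi\big\rangle,
\qquad K_1=BF^2B^*,\quad K_2=A\Psi(P)A^*,
\]
where the bar on $K_2$ conjugates the kernel.

The kernel of $K_1$ is negligible for $\dist_g(x,y)\geq h^{1-5\gamma}$. The operator $\Psi(P)$ is a superposition of the $U(\sigma)$ with $|\sigma|\leq Ch^\gamma$. By~\eqref{eq:kernel}, the times $|\sigma|\geq h^{1-6\gamma}$ contribute negligibly where $\dist_g(x,y)\leq h^{1-5\gamma}$. Cutting these times off replaces $\Psi$ by its convolution $\Psi_1$ with an approximate identity at scale $h^{6\gamma}$. In particular $\int|\Psi_1|\leq Ch^{1-\gamma}$.

Both operators now have symbols in $S_{6\gamma}$, up to a scalar factor. By~\eqref{eq:schur}, the principal symbol of $K_1\odot\overline{K_2}$ at $(x,\zeta)$ is bounded by
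\[
Ch^{-d}\int|b(x,\eta+\zeta)|^2\,\one_{\{|p_\mu(x,\eta+\zeta)-1|\leq Ch^{4\gamma}\}}\,|a(x,\eta)|^2\,|\Psi_1(p_\mu(x,\eta))|\dd\eta .
\]
On the support of the integrand, $|\eta|$ and $|\zeta|$ are bounded from below. On each sphere $|\eta|=\mathrm{const}$, the indicator confines $\eta\cdot\zeta$ to an interval of length $O(h^{4\gamma})$. It therefore confines $\eta$ to a set of measure $O(h^{2\gamma})$. So the symbol is $O(h^{-d}h^{1-\gamma}h^{2\gamma})$.

The lower order terms, and the remainder in the $L^2$ bound for $S_{6\gamma}$ operators, are $O(h^{1-d}h^{1/2-C\gamma})$ with $C$ depending only on $d$. For small $\gamma$ we conclude that $\norm{K_1\odot\overline{K_2}}\leq Ch^{1-d+\gamma}$.
\end{proof}

\subsection{The smallest singular value}

Let $E_2=\Pi\Op(e_2)^*\Op(e_2)\Pi$. Choose $\epsilon'>0$ with $(1+3\epsilon)(1-\epsilon')>1+2\epsilon$, and let $\mathcal E\subset\operatorname{Ran}\Pi$ be the spectral subspace of $E_2$ for the eigenvalues $\geq1-\epsilon'$. This space is deterministic.

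\begin{proposition}\label{pr:smin}
There is $c>0$ such that almost surely, for all large integers $n=1/h$ and all $\mu\in h^2\mathbb N_0$ close to $\mu_0$,
\[
\norm{Xf}\geq c\,\sigma_h\norm f\qquad\text{for all }f\in\mathcal E .
\]
\end{proposition}

\begin{proof}
The restriction $Y$ of $\sigma_h^{-1}X$ to $\mathcal E$ is a centered Gaussian matrix between spaces of dimension $O(h^{-2d})$. By Proposition~\ref{pr:var}, \eqref{eq:GH} and G\aa rding's inequality, for small $h$,
\[
1+\epsilon\leq\EE Y^*Y\leq C,\qquad\EE YY^*\leq1 .
\]
Since $\norm{\mathcal C_h}\leq Ch^{2s}$, Proposition~\ref{pr:HS} gives $\EE|\tr(YZ)|^2\leq Ch^\gamma\norm Z_\HS^2$ for every matrix $Z$. By Lemma~\ref{lem:RM}, the conclusion fails with probability at most $\exp(-ch^{-\gamma/2})$. For each $n$ there are $O(n^2)$ values of $\mu$, so the Borel--Cantelli lemma applies.
\end{proof}

\section{(SCC) implies polynomial observability}\label{section:CS}

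\subsection{Semiclassical estimate}

Let $\mathsf q=\varepsilon q+q_0$, where $\varepsilon>0$ and $q_0$ ranges over a bounded set of real functions in $C^\infty(M)$. Put $P_{\mathsf q}=P+h^2\mathsf q$.

\begin{proposition}\label{pr:semi}
Assume $\mathrm{SCC}(\mu_0,T)$. If $\Tc_{\mu_0,T}\neq\emptyset$, assume also~\eqref{NL} near $\mu_0$. Almost surely, the following holds for all large integers $n=1/h$ and all $\mu\in h^2\mathbb N_0$ in a fixed neighborhood of $\mu_0$. If $f$ has $P_{\mathsf q}$-spectrum in $\{|E-1|\leq h^{1-\gamma}/4\}$, then
\[
\norm f\leq Ch^{-s-1/2}\norm{e^{-itP_{\mathsf q}/2h}f}_{L^2((0,T)\times\omega)} .
\]
The exceptional set of $q$ does not depend on $\varepsilon$ or $q_0$.
\end{proposition}

\begin{proof}
Let $\norm f=1$ and $u(t)=e^{-itP_{\mathsf q}/2h}f$, and denote by $O$ the norm of $u$ in $L^2((0,T)\times\omega)$. The function $y(t)=U(-t)u(t)$ solves
\begin{equation}\label{eq:y}
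\partial_ty=-\tfrac{ih}2\,\mathsf q_ty,\qquad\mathsf q_t=U(-t)\mathsf qU(t).
\end{equation}
By Egorov's theorem and Lemma~\ref{lem:mult}, for $e\prec e'$,
\begin{equation}\label{eq:pseudoloc}
\norm{\Op(e)\mathsf q_tz}\leq C\norm{\Op(e')z}+Ch^\alpha\norm z ,
\end{equation}
and the same holds with $\Op(e)^*$ on the left.

\emph{Step 1: observed rays.} Let $\mathcal O\subset T^*M$ be the open set of points whose trajectory meets $\omega$ during $(0,T)$. For $e\in C_c^\infty(\mathcal O)$, set $\mathsf N(e)=\sup_{[0,T]}\norm{\Op(e)y}$. We claim that
\begin{equation}\label{eq:step1}
\mathsf N(e)\leq C(O+h^{1+\alpha}).
\end{equation}
Choose $\chi\in C_c^\infty((0,T)\times\omega)$ such that $J=\int U(-t)\chi(t)U(t)\dd t$ is elliptic on $\supp e$. Then $\Op(e)=E J+O(h^\infty)$, with $E$ microsupported in $\supp e$. Apply this to $y(t')=y(t)+(y(t')-y(t))$ under the integral. For $e\prec e'\prec e''$ supported in $\mathcal O$, we get from~\eqref{eq:y} and~\eqref{eq:pseudoloc}
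\[
\mathsf N(e)\leq CO+C\sup_{t,t'}\norm{\Op(e')(y(t')-y(t))}+O(h^\infty)\leq C\big(O+h\mathsf N(e'')+h^{1+\alpha}\big).
\]
Finitely many iterations give~\eqref{eq:step1}.

\emph{Step 2: the unobserved part.} Let $\Pi'$ be the spectral projector of $P$ on $\{|E-1|\leq h^{1-\gamma}/2\}$. By~\eqref{eq:DK}, $\Pi'f=f+O(h)$. Put
\[
f_1=\Op(e_1/a)\Pi'f,\qquad z(t)=y(t)-\Op(a)f_1,
\]
with $e_1=0$ and $f_1=0$ if $\Tc$ is empty. The function $1-e_1$ is the sum of an element of $C_c^\infty(\mathcal O)$ and of a symbol vanishing near $\Sigma_{\mu_0}$. Since $y(t)=f+O(h)$, Step 1 yields
\begin{equation}\label{eq:z}
\norm{z(t)}\leq C(O+h).
\end{equation}
If $\Tc$ is empty this reads $1\leq C(O+h)$, and we are done. Otherwise, use $\ad_P^k\Op(e_1/a)=O(h^k)$ and iterate~\eqref{eq:DK} to get $\Pi f_1=f_1+O(h^\infty)$. As $e_1\prec e_2$, it follows that $E_2f_1=f_1+O(h)$. Hence $\dist(f_1,\mathcal E)=O(h)$.

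\emph{Step 3: the scattered signal.} Integrate $\partial_t(\Op(\theta_t)^*y)$ over $(0,T)$. This gives
\[
\frac{ih}2\int_0^T\Op(\theta_t)^*\mathsf q_ty\dd t=\int_0^T\Op(\partial_t\theta_t)^*U(-t)u(t)\dd t .
\]
The right-hand side has norm at most $CO+O(h^\infty)$, because $\partial_t\theta_t\circ\varphi_{-t}$ is supported over $\omega$.

On the left, substitute $y=\Op(a)f_1+z$. The supports of the $\theta_t$ lie in a compact subset of $\mathcal O\setminus\supp a$. Choose $e_3\in C_c^\infty(\mathcal O\setminus\supp a)$ equal to $1$ near this set. By~\eqref{eq:pseudoloc}, \eqref{eq:step1} and~\eqref{eq:z},
\[
\norm{\Op(\theta_t)^*\mathsf q_tz}\leq C\norm{\Op(e_3)z}+Ch^\alpha\norm z\leq C(O+h^{1+\alpha}).
\]
By Lemma~\ref{lem:mult}, $X(\mathsf q)=\varepsilon X+O(h^\infty)$ and $\norm X\leq Ch^\alpha$. Therefore $\norm{Xf_1}\leq C(h^{-1}O+h^{1+\alpha})$. Proposition~\ref{pr:smin} and $\dist(f_1,\mathcal E)=O(h)$ give
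\[
\sigma_h\norm{f_1}\leq C(h^{-1}O+h^{1+\alpha}).
\]
By~\eqref{eq:z}, we have $1\leq C(\norm{f_1}+O+h)$. By~\eqref{eq:alpha}, $h^{1+\alpha}=o(\sigma_h)$. Hence $O\geq ch\sigma_h\geq ch^{s+1/2}$, where the last step uses $d\geq2$.
\end{proof}

\subsection{Back to the wave equation}

Write $\partial_tu=e^{-it\Aa}f_++e^{it\Aa}f_-$ and $f=(f_+,f_-)$, so that $\mathscr E(u)=\norm f^2$. Set $\norm f_{-k}=\norm{\langle\Aa\rangle^{-k}f}$ and $\Obs=\norm{\partial_tu}_{L^2((0,T)\times\omega)}$.

Suppose that $h^2\Aa^2=P_{\mathsf q}$ with $h=1/n$, and that the conclusion of Proposition~\ref{pr:semi} holds at a time $T_1<T$. We claim that, for large $n$ and every $k$,
\begin{equation}\label{eq:window}
\norm{\one_{[n,n+1)}(\Aa)f}\leq Cn^{s+1/2}\,\Obs+C_kn^{-k}\norm f_{-k}.
\end{equation}
To see this, take a cutoff $\chi$ supported in $[-1,1]$ and equal to $1$ near $0$. Set $\chi_n(\nu)=\chi(16(\nu-n)/n^\gamma)$ and
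\[
K(t,t')=\frac1{2\pi}\int\chi_n(\nu)\,e^{i(t'\nu-th\nu^2/2)}\dd\nu .
\]
Then
\[
\int K(t,t')\,\partial_tu(t')\dd t'=e^{-itP_{\mathsf q}/2h}\chi_n(\Aa)f_+ ,
\]
and $\chi_n(\Aa)f_+$ has the spectral localization required in Proposition~\ref{pr:semi}. For $t\in[0,T]$, integration by parts gives $|K(t,t')|\leq C_kn^\gamma\langle n^\gamma(t-t')\rangle^{-k}$. Each derivative in $t'$ costs at most a factor $Cn$.

Let $t$ range over an interval of length $T_1$ compactly contained in $(0,T)$. Split the $t'$-integral with a cutoff in $C_c^\infty(0,T)$ equal to $1$ near this interval. By Schur's test, the inner part is bounded by $C\,\Obs$ in $L^2_tL^2(\omega)$. In the outer part, the Fourier transform in $t'$ of the kernel is $O(n^{-\infty}\langle\nu\rangle^{-\infty})$. This proves~\eqref{eq:window} for $f_+$. The estimate for $f_-$ follows by complex conjugation.

\begin{proof}[Proof of Theorem~\ref{th:fixed}]
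We use Proposition~\ref{pr:semi} with $V=0$ and $q_0=V_0$. Put $\ell=s+2$. Summing~\eqref{eq:window} gives
\[
\norm f_{-\ell}\leq C\,\Obs+C\norm f_{-\ell-1}.
\]
Suppose that the last term cannot be removed. By compactness, there is then a nonzero $f$ in the space $\mathcal I$ of data with $\norm f_{-\ell}<\infty$ such that $\int\phi(t)\partial_tu\dd t$ vanishes on $\omega$ for all $\phi\in C_c^\infty(0,T)$.

Only such time averages enter the proof of~\eqref{eq:window}, so this estimate holds on $\mathcal I$ with $\Obs=0$. Hence the elements of $\mathcal I$ lie in the domain of every power of $\Aa$, and $\mathcal I$ is finite-dimensional by Riesz's theorem. It is stable under $\partial_t$, so it contains an eigenvector of $\partial_t$. This produces an eigenfunction of $-\Delta_g+\VV$ that vanishes on $\omega$, contradicting elliptic unique continuation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:large}]
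Let $\VV=\lambda V+\varepsilon q$. For $h=1/n$ we take $\mu=\lfloor\lambda\rfloor h^2$ and $q_0=(\lambda-\lfloor\lambda\rfloor)V$. For large $\lambda$, only the integers $n\geq\frac12\sqrt{\lambda\min V}$ matter, so $\mu$ stays in a compact interval.

For each $\mu_0$ in this interval, Proposition~\ref{pr:semi} applies at some time. If $\mu_0\in\mathcal M$, this follows from Proposition~\ref{pr:CC}. If $\mu_0\notin\mathcal M$, then $\Tc_{\mu_0,T}$ is empty for large $T$ by compactness. A finite covering gives one time $T$ for which~\eqref{eq:window} holds uniformly. We also take $T$ large enough for GCC to hold.

Split $f=f^\flat+f^\sharp$ at the frequency $K\lambda$, where $K$ is a large constant. Summing~\eqref{eq:window},
\[
\norm{f^\flat}\leq C\lambda^{s+1}\Obs+C\lambda^{-1}\norm f .
\]
Let $u^\sharp$ be the solution associated with $f^\sharp$. Then $\norm{(\VV-1)u^\sharp(t)}_{L^2}\leq CK^{-1}\norm{f^\sharp}$. On $[0,T]$, the solution $u^\sharp$ is therefore within $CK^{-1}\norm{f^\sharp}$, in energy norm, of the solution with potential $1$ and the same data. The latter is observable~\cite{RT74,BLR92}. For $K$ large we get
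\[
\norm{f^\sharp}\leq C\norm{\partial_tu^\sharp}_{L^2((0,T)\times\omega)}\leq C(\Obs+\norm{f^\flat}).
\]
Together, these estimates give $\norm f\leq C\lambda^{s+1}\Obs$ for large $\lambda$.
\end{proof}

\section{Exponential cost below the isoperimetric time}\label{section:CN}

This section proves Theorem~\ref{th:exp}. Choose $U$ with $T\mathcal F_\mu(U)<\mathcal N_\mu(U)$, and let $\Gamma=\partial U$. Fix $\delta\in(0,1/4)$ such that
\begin{equation}\label{eq:count}
(T+8\delta)(1+\delta)\,\mathcal F^\delta<\mathcal N_\mu(U),\qquad\mathcal F^\delta=\mathsf b_{d-1}\int_\Gamma(1+8\delta-\mu V)_+^{\frac{d-1}2}.
\end{equation}

\subsection{A wave without propagating trace}

Let $\phi_k$ be orthonormal Neumann eigenfunctions of $-\Delta_g+\VV$ in $U$, with eigenvalues $\tau_k^2$ such that $h\tau_k\in[1,1+\delta]$. By Weyl's law and the convexity of $E\mapsto E_+^{d/2}$, their number is at least
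\[
(2\pi h)^{-d}\big(\delta\mathcal N_\mu(U)+o(1)\big).
\]
Let $A_0=-h^2\Delta_\Gamma+\mu V|_\Gamma$ and $\Pi_\Gamma=\one_{[0,1+8\delta]}(A_0)$. The rank of $\Pi_\Gamma$ is $(2\pi h)^{1-d}(\mathcal F^\delta+o(1))$. We look for
\[
w(t)=\sum_kc_ke^{i\tau_kt}\phi_k,\qquad\sum_k|c_k|^2=1,
\]
such that $F(t)=\Pi_\Gamma(w(t)|_\Gamma)$ vanishes at all the points $t_j=2\pi hj/(\delta(1+\delta))$ that lie in $[-4\delta,T+4\delta]$. By~\eqref{eq:count}, there are fewer linear conditions than unknowns for small $h$. Hence such a $w$ exists. By elliptic regularity and the trace theorem, the traces of $w(t)$ on $\Gamma$ and on the parallel hypersurfaces are polynomially bounded in $1/h$, uniformly in $t$.

With $\sinc x=\sin x/x$, set
\[
\mathsf m(t)=\sinc^n(et/\delta),\qquad n=\lfloor\delta^3/(2eh)\rfloor .
\]
Then $\mathsf m(0)=1$, the frequencies of $\mathsf m$ lie in $[-\delta^2/2h,\delta^2/2h]$, and $|\mathsf m(t)|\leq(\delta/e|t|)^n$. The function $\widetilde F=e^{-i(1+\delta/2)t/h}F$ has frequencies in $[-\delta/2h,\delta/2h]$. Shannon's formula, applied to $\widetilde F(\cdot)\,\mathsf m(t-\cdot)$, gives
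\[
\widetilde F(t)=\sum_j\widetilde F(t_j)\,\mathsf m(t-t_j)\sinc\big(\delta(1+\delta)(t-t_j)/2h\big).
\]
For $t\in[-3\delta,T+3\delta]$, only the terms with $|t-t_j|\geq\delta$ remain. Therefore
\begin{equation}\label{eq:F}
\norm{F(t)}_{L^2(\Gamma)}\leq Ce^{-c_1/h},\qquad t\in[-3\delta,T+3\delta].
\end{equation}

\subsection{A Carleman estimate in a collar}

Let $r$ be the distance to $\Gamma$ in $U$. Write the volume element near $\Gamma$ as $j(r,y)^2\dd r\dd y$, with $j(0,\cdot)=1$.

\begin{lemma}\label{lem:Carleman}
There are $\ell,c_3>0$ such that
\[
\int_{-2\delta}^{T+2\delta}\int_{\{r<\ell/4\}}|w|^2+|h\partial_rw|^2\leq Ce^{-c_3/h}.
\]
\end{lemma}

\begin{proof}
Let $\Delta_r$ be the Laplacian of the level set at distance $r$. The operators $A(r)=-h^2j\Delta_rj^{-1}+\mu V$ are selfadjoint and nonnegative on $L^2(\Gamma)$. They satisfy $A(0)=A_0$ and $|\langle A'z,z\rangle|\leq C\langle(A+1)z,z\rangle$.

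Fix $t_*\in[-2\delta,T+2\delta]$ and write $\tilde t=t-t_*$. The function $W=e^{-\tilde t^2/2h}jw$ solves
\[
(-h^2\partial_r^2+A(r)-S-iK)W=\beta W,\qquad\partial_rW=\beta_0W\ \text{ at }r=0 .
\]
Here $\norm\beta_{L^\infty}\leq Ch$, the function $\beta_0(y)$ is real and bounded, and
\[
S=(hD_t)^2-\tilde t^2,\qquad K=-(\tilde t\,hD_t+hD_t\,\tilde t),\qquad i[S,K]=-4h\big((hD_t)^2+\tilde t^2\big).
\]
The function $W$ has Gaussian tails in time, and also in the frequency $hD_t$ outside $[1,1+\delta]$. Together with~\eqref{eq:F}, this gives, in $L^2(\RR\times\Gamma)$ and for each $r$,
\begin{equation}\label{eq:gauss}
\norm{hD_tW(r)}^2\leq(1+5\delta)\norm{W(r)}^2+\mathsf e,\qquad
\norm{\tilde tW(r)}^2\leq\norm{W(r)}^2+\mathsf e,\qquad
\norm{\Pi_\Gamma W(0)}^2\leq\mathsf e .
\end{equation}
We write $\mathsf e$ for quantities that are $O(e^{-c_2/h})$, with $c_2>0$ depending only on $\delta$.

Let $\varkappa=\sqrt\delta$ and $\Phi(r)=-\varkappa r+\mathsf kr^2/2$, where $\mathsf k$ is a large constant chosen below. Take $\ell\leq\min(\varkappa/2\mathsf k,\ c_2/\varkappa)$, smaller than the width of the collar. Then $-\varkappa\leq\Phi'\leq-\varkappa/2$ on $[0,\ell]$. Let $\chi$ be supported in $[0,\ell)$ and equal to $1$ on $[0,3\ell/4]$, and set $v=e^{\Phi/h}\chi W$. The conjugated operator is $L=L_1+L_2$, where
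\[
L_1=-h^2\partial_r^2-\Phi'^2+A-S,\qquad L_2=2\Phi'h\partial_r+h\mathsf k-iK .
\]
We integrate by parts in $r$, using $h\partial_rv(0)=(-\varkappa+h\beta_0)v(0)$. The boundary term containing $K$ vanishes, because $\beta_0$ is real and commutes with $K$. We obtain
\begin{align*}
2\operatorname{Re}\langle L_1v,L_2v\rangle={}&4h\mathsf k\big(\norm{h\partial_rv}^2+\norm{\Phi'v}^2\big)-2h\langle\Phi'A'v,v\rangle-4h\big(\norm{hD_tv}^2+\norm{\tilde tv}^2\big)\\
&+2h\varkappa\big\langle(A_0-S-2\varkappa^2+O(h))v(0),v(0)\big\rangle .
\end{align*}
We have $A_0\geq(1+8\delta)(1-\Pi_\Gamma)$ and $S\leq(hD_t)^2$. By~\eqref{eq:gauss}, the last inner product is therefore at least $\frac\delta2\norm{v(0)}^2-\mathsf e$ for small $h$. Computing $\langle L_1v,v\rangle$ and using~\eqref{eq:gauss} again,
\[
\langle Av,v\rangle\leq\norm{L_1v}\norm v+C\norm v^2+Ch\norm{v(0)}^2+\mathsf e ,
\]
with $C$ independent of $\mathsf k$. Now $\norm{Lv}^2\geq\norm{L_1v}^2+2\operatorname{Re}\langle L_1v,L_2v\rangle$ and $4\norm{\Phi'v}^2\geq\delta\norm v^2$. For $\mathsf k$ large, and then $h$ small, this yields
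\[
h\big(\norm v^2+\norm{h\partial_rv}^2\big)\leq C\norm{Lv}^2+\mathsf e .
\]
We have $Lv=\beta v+e^{\Phi/h}[-h^2\partial_r^2,\chi]W$, and the first term is absorbed by the left-hand side. On the support of the commutator $\Phi\leq-3\varkappa\ell/8$, whereas $\Phi\geq-\varkappa\ell/4$ for $r\leq\ell/4$. Since $\varkappa\ell\leq c_2$, it follows that
\[
\int_{\{r<\ell/4\}}|W|^2+|h\partial_rW|^2\leq Ch^{-C}e^{-\varkappa\ell/4h}.
\]
Integrating with respect to $t_*$ proves the lemma.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{th:exp}]
Let $\chi_1(r)$ be equal to $1$ near $r=0$ and supported in $\{r<\ell/4\}$. Extend $\widetilde w=(1-\chi_1)w$ by zero to $M$; it vanishes on $\omega$. By Lemma~\ref{lem:Carleman}, $\widetilde w$ solves~\eqref{eq:WE} up to an error that is $O(e^{-c/h})$ in $L^2((-2\delta,T+2\delta)\times M)$. Moreover, $\norm{\widetilde w(t_1)}_{L^2}\geq1/2$ for some $t_1\in[0,T]$.

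Let $u$ be the solution with the same Cauchy data as $\widetilde w$ at time $t_1$. In energy norm, $u-\widetilde w$ is $O(e^{-c/h})$ on $[-2\delta,T+2\delta]$, and it is polynomially bounded in $1/h$ for all times.

It remains to remove the high frequencies. Set $k(t)=\mathsf m(t)\sin(3t/2h)/(\pi t)$. Its Fourier transform equals $1$ on $\{|\nu|\leq(1+\delta)/h\}$ and vanishes for $|\nu|\geq2/h$. Also $\norm k_{L^1}\leq C/h$ and $\int_{|t|\geq\delta}|k|\leq Ce^{-c/h}$. The time convolution $u^\flat=k*u$ is a solution with frequencies at most $2/h$. Since $k*\widetilde w=\widetilde w$, the difference $u^\flat-\widetilde w=k*(u-\widetilde w)$ is exponentially small in energy norm on $[0,T]$. Using $\VV\geq h$, we obtain
\[
\mathscr E(u^\flat)\geq ch,\qquad\int_0^T\norm{\partial_tu^\flat}_{L^2(\omega)}^2\dd t\leq Ce^{-c/h},
\]
which proves the theorem.
\end{proof}

\section{Some examples}\label{section:examples}

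\subsection{Barrels}

\begin{lemma}\label{lem:barrel}
If $\Bc$ is a barrel, $\omega=M\setminus\Bc$ and $T>T_\Bc$, then $\mathrm{SCC}(0,T)$ holds.
\end{lemma}

\begin{proof}
It is enough to construct $a$ and $\theta$ on the unit cosphere bundle. They can then be extended by homogeneity and cut off near it.

\emph{Reduced dynamics.} Let $v\in[-1,1]$ be the component of $\xi$ along $\mathrm dx$. Along geodesics, $\dot x=v$ and $\dot v=(1-v^2)R'/R$, and $R^2(1-v^2)$ is constant. We call \emph{world line} the graph $t\mapsto x(t)$ of a solution.

Let $\nu$ be the image of the surface measure of $\mathbb S^{d-1}$ under a coordinate function. Then $\int\mathrm d\nu=d\,\mathsf b_d$ and $\int v_+\dd\nu=\mathsf b_{d-1}$. The measure $R^{d-1}\dd x\dd\nu(v)$ is invariant, and it induces a measure $\mathfrak m$ on world lines. In terms of their intersections with a curve $x=\mathsf x(t)$,
\begin{equation}\label{eq:flux}
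\mathrm d\mathfrak m=|v-\dot{\mathsf x}|\,R^{d-1}\dd t\dd\nu(v).
\end{equation}
If $f$ depends only on $(x,v)$, then $\mathcal Sf(x,v)=\int k(v,v')f(x,v')\dd\nu(v')$. The kernel $k$ is symmetric, and it is positive and continuous for $v\neq v'$.

\emph{Counting.} Since $R\geq R(0)=R(L)$, a world line that enters $[0,L]$ transversally crosses it monotonically and leaves it transversally. Let $\mathcal P$ be the set of these passages that take place within $(0,T)$. Let $\Tc$ be the set of world lines that stay in $[0,L]$ during $[0,T]$.

The lines entering during $(0,T)$ have total measure $T\mathsf b_{d-1}|\partial\Bc|/|N|$. Up to a null set, each of them either belongs to $\mathcal P$ or is still in $[0,L]$ at time $T$. Those of the second kind have measure at most $d\,\mathsf b_d|\Bc|/|N|-\mathfrak m(\Tc)$. Therefore $T>T_\Bc$ implies $\mathfrak m(\mathcal P)>\mathfrak m(\Tc)$.

Choose a compact set $K_2\subset\mathcal P$ with null boundary, and a compact neighborhood $K_1$ of $\Tc$, such that $\mathfrak m(K_2)>\mathfrak m(K_1)$. Shrinking $K_1$, we may assume that for some $\delta>0$:
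\begin{itemize}
\item the passages of $K_2$ extend to monotone crossings of $[-2\delta,L+2\delta]\subset I$ within $(0,T)$;
\item the lines of $K_1$ stay in $(-\delta,L+\delta)$ during $[0,T]$.
\end{itemize}
Every $z\in K_1$ then meets every $z'\in K_2$. At a meeting their velocities $v,v'$ differ, by uniqueness for the reduced equation. Hence
\[
\mathcal K(z,z')=\sum_{\text{meetings}}\frac{k(v,v')}{|v-v'|\,R(x)^{d-1}}
\]
is continuous and positive on $K_1\times K_2$.

\emph{Weights.} We also denote by $\mathcal K$ the integral operator with this kernel, and by $\mathcal K^*$ its transpose. By Birkhoff's theorem~\cite{Bir57}, both are strict contractions for Hilbert's projective metric on positive continuous functions. Inversion is an isometry of this metric. So the map $\mathsf a\mapsto1/\mathcal K(1/\mathcal K^*\mathsf a)$ has a projective fixed point. This is the classical solution of Schr\"odinger's system; see~\cite{Beu60}. We obtain positive continuous functions $\mathsf a$ on $K_1$ and $\mathsf c$ on $K_2$, and a constant $\varrho$, with
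\[
\mathsf a\,\mathcal K\mathsf c=\varrho,\qquad\mathsf c\,\mathcal K^*\mathsf a=1 .
\]
Integrating both identities gives $\varrho=\mathfrak m(K_2)/\mathfrak m(K_1)>1$. Approximating from below, uniformly on $\Tc$ for $\mathsf a$ and in $L^1$ for $\mathsf c$, we find smooth functions $a$ and $\beta$, supported in the interiors of $K_1$ and $K_2$, such that
\[
a^2\,\mathcal K\beta^2>1\ \text{ on }\Tc,\qquad\sup\beta^2\,\mathcal K^*a^2<1 .
\]
We regard $a$ as a function of the initial point of the geodesic.

Let $t(z')$ be the time at which the passage $z'$ crosses $x=L/2$. Take a finite quadratic partition of unity $\sum_i\chi_i^2=1$ on $[0,T]$, with supports of length less than $L$. Take $\chi\in C_c^\infty(-2\delta,L+2\delta)$ equal to $1$ on $[-\delta,L+\delta]$. If $(t,x,v)$ lies on the extended passage $z'\in K_2$, set
\[
b^i_t(x,v)=\chi_i(t(z'))\,\beta(z')\,\chi(x),
\]
and set $b_t^i=0$ elsewhere. This function is constant along geodesics, except over $\supp\chi'\subset\omega$. Thus $\theta_t=b_t\circ\varphi_t$ has the first property of Definition~\ref{df:SCC}.

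By~\eqref{eq:flux}, $G=a^2\mathcal K\beta^2>1$ on $\Tc$. Likewise, $H(\rho)$ is the sum, over the passages $z'$ of the geodesic through $\rho$, of $(\beta^2\mathcal K^*a^2)(z')$ times the projector onto the unit vector $(\chi_i(t(z')))_i$. The times $t(z')$ of distinct passages differ by at least $L$, so these vectors are orthogonal. Hence $\norm H<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:barrel}]
The sets $U=(\delta,L-\delta)\times N$ show that $\Tiso(0)\geq T_\Bc$. The first point is then Corollary~\ref{cor:exp}. The second follows from Lemma~\ref{lem:barrel} and Theorem~\ref{th:fixed}, applied to a sequence of times decreasing to $T_\Bc$.

For the third, let $\mathcal G_n$ be the set of potentials for which $\Cost(\VV,T,\Lambda)<e^{\sqrt\Lambda}$ for some $\Lambda>n$ outside the spectrum of $\Aa$. This set is open in $L^\infty$, because the spectral projector is finite-dimensional and depends continuously on $\VV$. Given a positive $V_0\in C^\infty(M)$ and $k$, take $s>k+1+d/2$. By the second point, $\mathcal G_n$ contains potentials $V_0+\varepsilon q$ arbitrarily close to $V_0$ in $C^k$. After smoothing, it contains such potentials in $C^\infty$. So $\mathcal G_n$ is open and dense among positive smooth potentials, and $\bigcap_n\mathcal G_n$ is the required residual set.
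\end{proof}

\subsection{From the crossing condition to (SCC)}

\begin{proof}[Proof of Proposition~\ref{pr:CC}]
Consider a chord $\varphi_t(\rho')$, $t_1\leq t\leq t_2$. We associate with it a function $\theta_t(\rho)=\chi(t)\beta(\rho)$. Here $\beta$ is a cutoff near $\rho'$, and $\chi\in C_c^\infty(\RR)$ equals $1$ on $[t_1,t_2]$ with $\chi'$ supported near $t_1$ and $t_2$. If the supports are small, $\partial_t\theta$ has the support property of Definition~\ref{df:SCC}.

Suppose that the trajectory of $\rho\in\Sigma_\mu$ never meets $\omega$. By~\eqref{CC} and a time shift, some chord is at the same point of $M$ as this trajectory at the same time. The two momenta are different and have the same length, so they are nonzero. Hence
\[
I_\theta(\rho):=\int\int_{|\eta|=|\xi(t)|}|b_t(x(t),\eta)|^2\dd S(\eta)\dd t>0,\qquad(x(t),\xi(t))=\varphi_t\rho .
\]
By compactness, there are $T_0,c>0$ and finitely many such functions $\theta^1,\dots,\theta^J$, supported in $|t|<T_0$, with the following property. Every $\rho\in\Sigma_\mu$ either meets $\omega$ for some $|t|<T_0$, or satisfies $\sum_jI_{\theta^j}(\rho)\geq c$. There is also $c_0>0$ such that a trajectory passing at time $t$ within distance $c_0$ of $\supp b_t^j$ meets $\omega$ during $(-T_0,T_0)$.

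Let $T=2KT_0$. As components of $b$, take the $JK$ time translates of the $b^j$ centered at $T_0,3T_0,\dots,(2K-1)T_0$. Take $a$ with values in $[0,a_0]$, equal to $a_0$ on $\Tc_{\mu,T}$. If its support is close enough to $\Tc_{\mu,T}$, then $\dist(\supp a_t,\supp b_t)\geq c_0/2$ for all $t$.

The matrix $H$ is block diagonal, so $\norm H\leq Ca_0^2$ with $C$ independent of $K$. On the other hand, $G\geq c'Ka_0^2$ on $\Tc_{\mu,T}$. We choose $a_0^2=1/(2C)$, and then $K$ large.
\end{proof}

\subsection{Checking the geometric hypotheses}

\begin{proof}[Proof of Proposition~\ref{pr:examples}]
1. On $(\RR/\ell\mathbb Z)\times N$, consider the direction $(v,\sqrt{1-v^2}\,\eta)$ with $0<|v|<1$. It returns at time $t$ only if $tv\in\ell\mathbb Z$ and $t\sqrt{1-v^2}$ is a return time of $\eta$ in $N$. For each $\eta$, this leaves countably many values of $v$.

For an analytic metric, if the loops at $x$ have positive measure, then all geodesics from $x$ return at a common time~\cite{SZ02}. By connectedness, their lifts to the universal cover also meet at that time. None of them minimizes beyond it, so the universal cover is compact.

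2. On a flat torus, a geodesic with rationally independent direction is dense in both time directions. Hence every point lies on a chord.

On a surface, let $\gamma$ be a geodesic that never meets $\omega$. Join a point of $\gamma$ to a point of $\omega$ by a geodesic; it is transversal to $\gamma$. The nearby unit covectors based on $\gamma$ flow out to an open subset of $S^*\omega$. By Poincar\'e recurrence, almost every point of this subset returns to $S^*\omega$ at arbitrarily negative times. Any such point gives a chord that crosses $\gamma$.

3. Clearly $\mu_0\in\mathcal M$. Let the tube shrink, and take a limit of trajectories that remain in it. We obtain a complete trajectory in some $\Sigma_\mu$ that projects into $\gamma$. It is not stationary, since $\gamma$ contains no critical point of $V$, so it covers an arc of $\gamma$. On this arc, the geodesic curvature $\kappa_g$ satisfies
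\[
(1-\mu V)\kappa_g=-\tfrac\mu2\,\partial_nV,
\]
and the same relation holds for $\mu_0$. By analyticity, $\kappa_g$ does not vanish identically on the arc. Hence $\mu=\mu_0$.

For thin tubes, $\mathcal M$ is therefore contained in $(0,1/\max V)$. For $\mu$ in this interval, the trajectories are the geodesics of the analytic metric $(1-\mu V)g$. The first two points then give~\eqref{NL} and~\eqref{CC}.
\end{proof}

\appendix
\section{The smallest singular value of a Gaussian matrix}\label{app}

For a finite sum $Y=\sum_ig_iY_i$ of matrices with independent standard Gaussian coefficients, set
\[
v(Y)^2=\sup_{\norm Z_\HS=1}\EE|\tr(YZ)|^2 .
\]
We use the following consequence of~\cite[Theorem 2.1]{BBH23}. Let $\mathbf Y=\mathbf Y_0+\sum_ig_i\mathbf Y_i$ be selfadjoint of size $D\geq2$. Put $\sigma^2=\norm{\sum_{i\geq1}\mathbf Y_i^2}$ and $v=v(\mathbf Y-\mathbf Y_0)$. Let
\[
\mathbf Y_{\mathrm{free}}=\mathbf Y_0\otimes1+\sum_i\mathbf Y_i\otimes s_i,
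\]
where $(s_i)$ is a free semicircular family. Then, for every $t\geq0$, with probability at least $1-e^{-t^2}$, the spectrum of $\mathbf Y$ lies within distance
\[
C\big((v\sigma)^{1/2}(\log D)^{3/4}+vt\big)
\]
of the spectrum of $\mathbf Y_{\mathrm{free}}$, where $C$ is a universal constant.

\begin{lemma}\label{lem:RM}
Let $\epsilon,\gamma,C_0>0$. Assume that $Y$ has at most $C_0h^{-C_0}$ rows and columns, and that
\[
1+\epsilon\leq\EE Y^*Y\leq C_0,\qquad\EE YY^*\leq1,\qquad v(Y)^2\leq C_0h^\gamma .
\]
There is $c>0$ such that, for small $h$, with probability at least $1-\exp(-h^{-\gamma/2})$, one has $\norm{Yz}\geq c\norm z$ for all $z$.
\end{lemma}

\begin{proof}
The bound on the free model is the Fock space argument of Haagerup--Pisier~\cite{HP93}. Realize $s_i=l_i+l_i^*$, where the creation operators satisfy $l_i^*l_j=\delta_{ij}$. The operators $Y^+=\sum_iY_i\otimes l_i$ and $Y^-=\sum_iY_i\otimes l_i^*$ satisfy
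\[
(Y^+)^*Y^+=\EE Y^*Y\otimes1,\qquad Y^-(Y^-)^*=\EE YY^*\otimes1 .
\]
Hence $Y_{\mathrm{free}}=Y^++Y^-$ is bounded below by $\sqrt{1+\epsilon}-1$ and above by $\sqrt{C_0}+1$. Consider
\[
\mathbf Y=\begin{pmatrix}0&Y^*\\Y&1\end{pmatrix}.
\]
The Schur complement of its free model is $-Y_{\mathrm{free}}^*Y_{\mathrm{free}}$. So $\mathbf Y_{\mathrm{free}}$ is invertible, and its spectrum avoids an interval $(-2c,2c)$ that depends only on $\epsilon$ and $C_0$.

We apply the result quoted above with $t=h^{-\gamma/4}$. The error term tends to $0$ with $h$. With the stated probability, the spectrum of $\mathbf Y$ therefore avoids $(-c,c)$. Applying $\mathbf Y$ to the vector $(z,0)$ gives $\norm{Yz}\geq c\norm z$.
\end{proof}

\end{document}
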